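\documentclass{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,hyperref}
\usepackage[a4paper,total={6in,8.6in}]{geometry}

\title{An Energy Bound in the General Linear Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\maketitle

\begin{abstract}
We prove an energy bound for finite sets of invertible $d\times d$ matrices in characteristic zero, with an exponent that does not depend on $d$. It implies that a set with $|AA|\le K|A|$ is covered by $O_d(K^C)$ cosets of a soluble subgroup, where $C$ is absolute. Up to the constant factor, this answers in characteristic zero a question of Pyber and Szab\'o. It also confirms the bound proposed by Breuillard and Green for approximate subgroups of unitary groups.
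\end{abstract}

\section{Introduction}

Let $\F$ be a field of characteristic zero and $A$ a finite subset of $\GL_d(\F)$. We write $AA$, $A^3$, and so on for product sets. The two energies of $A$ are
\[
E(A):=|\{g,h,u,v\in A: g^{-1}h=u^{-1}v\}|,\qquad E^*(A):=|\{g,h,u,v\in A: gh=uv\}|.
\]
By Cauchy--Schwarz, upper bounds on energy force growth:
\begin{equation}\label{cs}
|A^{-1}A|\ge |A|^4/E(A),\qquad |AA|\ge |A|^4/E^*(A).
\end{equation}

A set concentrated on a coset of a suitable subgroup can have energy close to $|A|^3$. For affine maps of the line, Petridis, Roche-Newton, Rudnev and Warren \cite{PRRW} gave a strong converse.\footnote{We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ for $|X|\le CY$. Subscripts show what $C$ may depend on.}

\begin{theorem}[\cite{PRRW}]
If $A\subset\mathrm{Aff}(\F)$ has at most $m$ elements in any coset of the unipotent subgroup and at most $M$ in any coset of a torus, then $\max\{E(A),E^*(A)\}\ll m^{1/2}|A|^{5/2}+M|A|^2$.
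\end{theorem}

Their idea is to slice the solutions of the energy equation according to cosets of a subgroup, and to read each slice as an incidence problem. We seek an energy bound of the same kind, also using incidences, for a question about matrices of large size.

Following work of Helfgott \cite{He} and Hrushovski \cite{Hr}, Breuillard, Green and Tao proved the following.

\begin{theorem}[\cite{BGT}]\label{t:BGT}
If $A\subset\GL_d(\C)$ is finite and symmetric and $|A^3|\le K|A|$, then $A$ is covered by $O_d(K^{C(d)})$ cosets of a nilpotent subgroup.
\end{theorem}

Their method gives $C(d)=\exp(d^{O(1)})$, see \cite{BGTnote}. Pyber and Szab\'o \cite{PS} treated arbitrary fields, with a finite-by-soluble subgroup. Eberhard, Murphy, Pyber and Szab\'o \cite{EMPS} obtained a finite-by-nilpotent subgroup normalised by $A$. In all these results the exponent depends on $d$.

Pyber and Szab\'o \cite[Section 1]{PS} raised the problem of covering $A$ by $K^C$ cosets of a virtually soluble subgroup, with $C$ independent of the dimension. They presented it as a non-commutative counterpart of the polynomial Freiman--Ruzsa conjecture. The problem was open even for the unitary group. There Breuillard and Green \cite{BG} proved the bound $O_d(K^{O(d)})$ and suggested that $O_d(K^C)$ might be the truth.

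\section{Main results}

\begin{theorem}\label{t:main}
There is an absolute constant $\delta>0$ with the following property. Let $\F$ have characteristic zero, and let $A\subset\GL_d(\F)$ be a finite set with at most $M$ elements in any coset of a soluble subgroup. Then
\[
\max\{E(A),E^*(A)\}\ll_d M^{\delta}|A|^{3-\delta}.
\]
\end{theorem}

The implied constant has to depend on $d$, as the group of permutation matrices shows. Our value of $\delta$ is very small, and we do not estimate the implied constant.

\subsection*{Two applications to growth in groups}

\begin{corollary}\label{c:cover}
Let $\F$ have characteristic zero and let $A\subset\GL_d(\F)$ be finite, with $|AA|\le K|A|$. Then $A$ is covered by $O_d(K^C)$ left cosets of a soluble subgroup, where $C$ is absolute.
\end{corollary}

Once $K$ is large in terms of $d$, this is the bound $K^{C+1}$ that Pyber and Szab\'o ask for. We do not obtain their bound, free of any constant factor, for small $K$, and we say nothing in positive characteristic. Unlike Theorem \ref{t:BGT}, the corollary gives a soluble subgroup rather than a nilpotent one. In the unitary group this makes no difference, and the question of Breuillard and Green is answered in full.

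\begin{corollary}\label{c:unitary}
A finite set $A\subset\mathrm U_d(\C)$ with $|AA|\le K|A|$ is covered by $O_d(K^C)$ left cosets of a maximal torus, where $C$ is absolute. If $A$ is a $K$-approximate group, $K\ge2$, then it is $O_d(K^C)$-controlled, in the sense of \cite{BG}, by a $K^C$-approximate group of simultaneously diagonalisable matrices.
\end{corollary}

\subsection*{An entropy inequality}

We write $\HH$ for Shannon entropy and $\II$ for mutual information. Let $g=(g_1,g_2,g_3,g_4)$ be a finitely supported random quadruple in $\GL_d(\R)$. Put $p=g_1g_2g_3g_4$, and let $\hat g_i$ be the triple obtained by omitting $g_i$. For a small absolute constant $c>0$, set $\theta=(1+c)/4$, $\lambda=10d^2$ and
\[
\Cor(g)=\sum_i\II(g_i;\hat g_i),\qquad \Psi(g)=\theta\sum_i\HH(g_i)-\HH(p)-\lambda\Cor(g).
\]
All the results above come from the next one.

\begin{theorem}\label{t:ent}
If the support of each $g_i$ has at most $M$ elements in any coset of a soluble subgroup, then $\Psi(g)\le c\log M+O_d(1)$.
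\end{theorem}

The proof has two halves. First we slice the equation $g_1g_2g_3g_4=p$ along cosets, for every algebraic subgroup. An extremal counterexample gains nothing from any such slicing. This forces it to be almost Zariski dense in a subgroup, which has a simple quotient. Then, in that quotient, we bound the incidences between points $(x,y)$ and the ``lines'' $xhy=q$. The main new tool, Lemma \ref{l:LS}, says that a subspace of a Lie algebra which is closed under brackets up to $k$ dimensions lies within $O(k)$ dimensions of a subalgebra.

Several other ideas are borrowed. Conditioning an extremiser of an entropy functional comes from Gowers, Green, Manners and Tao \cite{GGMT}. Partitioning with polynomials of bounded degree comes from Solymosi and Tao \cite{ST}. Breuillard and Green \cite{BG}, following Solymosi, found large centralisers from pairs of nearby points. Bays, Dobrowolski and Zou \cite{BDZ} applied incidence bounds to approximate subgroups in weak general position.

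\section{Proofs}

\subsection{Tools}

Varieties are complex. The \emph{complexity} of a variety or rational map bounds the number of variables and the number and degrees of the defining polynomials. A \emph{real variety} is an irreducible variety, defined over $\R$, whose real points are Zariski dense. The real points of a variety $V$ are covered by real subvarieties, whose number and complexity are bounded in terms of the complexity of $V$.

In Sections 3.1 and 3.2, maps and subspaces are defined over $\R$, and subgroups are algebraic and defined over $\R$. Gothic letters denote Lie algebras. For rational maps $\phi,\psi$ on an irreducible variety, $\dim\phi$ is the dimension of the image and $\dim(\phi|\psi)=\dim(\phi,\psi)-\dim\psi$. For subspaces, $\dist(S,S')=\dim(S+S')-\dim(S\cap S')$.

Given an irreducible $X\subset\GL_d$, let $T_x\subset\mathfrak{gl}_d$ be its tangent space at $x$, translated on the left to the identity. For a subspace $S$ put $D_X(S)=\dim(T_x+S)/S$, with $x$ generic. For a subgroup $L$ put $D_X(L)=D_X(\mathfrak l)=\dim XL/L$.

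The next statement is the partition of Guth and Katz \cite{GK}, applied to $e$ algebraically independent coordinates on $X$, together with \cite[Theorem A.2]{ST}.

\begin{theorem}\label{t:part}
Let $\mu$ be a finitely supported probability measure on the real points of a real variety $X$ of dimension $e$, and let $r\ge1$. There is a polynomial of degree at most $r$, not identically zero on $X$, such that the real points off its zero set split into $O(r^e)$ cells of measure $O(r^{-e})$. A subvariety of dimension $k$ meets $O(r^k)$ cells. Likewise, if $X$ and $Y$ are both partitioned, a $k$-dimensional subvariety of $X\times Y$ meets $O(r^k)$ products of cells. The implied constants depend only on the complexities of the varieties.
\end{theorem}

The two parts of the following lemma go back to Flanders \cite{Fl} and to Duflo and Vergne \cite{DV}.

\begin{lemma}\label{l:F}
\textup{(i)} Let $\beta:P\times Q\to V$ be bilinear and let $\rho\in Q$ maximise $\dim\beta(P,\rho)$. If $\beta(x,\rho)=0$, then $\beta(x,Q)\subset\beta(P,\rho)$.

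\textup{(ii)} Let $P,Q$ be subspaces of a Lie algebra. Among the functionals vanishing on $P$, let $\ell$ maximise the rank of the form $\ell([x,y])$ on $Q$. Then the radical $Q_0$ of this form satisfies $[Q_0,Q_0]\subset P$.
\end{lemma}

\begin{proof}
If $\beta(x,\rho')\notin\beta(P,\rho)$, then $\beta(\cdot,\rho+t\rho')$ has larger rank for small $t\ne0$. This proves (i). For (ii), apply (i) to the map $Q\times P^\perp\to Q^*$, $(x,\ell')\mapsto\ell'([x,\cdot])$. The image for $\ell'=\ell$ is the annihilator of $Q_0$.
\end{proof}

We also need three lemmas on Lie algebras, which are proved in the appendix.

\begin{lemma}\label{l:LS}
Let $W\subset W^+$ be subspaces of a finite-dimensional real Lie algebra, with $[W,W]\subset W^+$ and $\dim W^+/W\le k$. Then there is a subalgebra $\s$ with $\dist(\s,W)=O(k)$. The implied constant is absolute.
\end{lemma}

\begin{lemma}\label{l:Ax}
Let $X\subset\GL_d$ be a real variety, $H$ a subgroup and $\s\subset\h$ a subalgebra. Put $k=D_X(\s)-D_X(H)$. There is a subgroup $L\le H$, of complexity bounded in terms of those of $X$ and $H$, with
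\[
D_X(L)\le D_X(H)+4k,\qquad \dim L\le\dim\s+k.
\]
\end{lemma}

\begin{lemma}\label{l:CD}
Let $\g$ be a simple real Lie algebra of dimension $n>7000$. Every subspace $P$ with $\dim P\le0.9n$ contains an element $\xi$ with $\dim[\g,\xi]\ge\frac{242}{241}\dim P$.
\end{lemma}

\subsection{Proof of Theorem \ref{t:ent}}

Fix $\epsilon=0.999$, $c_0=10^{-5}$, $c_1=c_0^2/8$ and $c_2=c_1/32$. We take $c\le c_2/2$, and small enough for Proposition \ref{p:D}. Note that
\begin{equation}\label{triv}
\HH(p)\ge\HH(g_i|\hat g_i)\ge\HH(g_i)-\Cor(g),\qquad\text{so}\qquad\Psi(g)\le\tfrac c4\sum_i\HH(g_i).
\end{equation}
If $s$ is a function of $g$, let $\Psi(g|s)$ be the average of $\Psi$ over the conditional laws given $s$. The \emph{gain} $\pi(s)=\Psi(g|s)-\Psi(g)$ equals
\begin{equation}\label{gain}
\pi(s)=\II(p;s)-\theta\sum_i\II(g_i;s)+\lambda\sum_i\big(\HH(s)-\HH(s|g_i)-\HH(s|\hat g_i)\big).
\end{equation}
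In particular $|\pi(s)|\ll_d\HH(s)$.

\subsubsection*{Extremal counterexamples}

Suppose that the theorem fails for some $d$. Say that $g$ has type $(m,\Delta)$ if each $g_i$ lies in a real variety $Z_i\subset\GL_d$ of complexity at most $\Delta$, with $\sum\dim Z_i\le m$. Take the least $m$ such that $\Psi(g)-c\log M$ is unbounded on some type $(m,\Delta)$, and fix this $\Delta$. Let $B_N$ be the supremum over those $g$ of this type which take at most $N$ values. Then $B_N$ is finite and tends to infinity.

Fix a non-principal ultrafilter on the integers. From now on everything depends on $N$, statements hold for almost all $N$, and limits are taken along the ultrafilter. \emph{All varieties, maps and subgroups have complexity bounded independently of $N$}, so their dimensions are constants. Implied constants do not depend on $N$.

Call $g$ \emph{extremal} if it has type $(m,\Delta)$, takes at most $N$ values, and $\Psi(g)-c\log M\ge B_N-O(1)$. Conditioning preserves the type and the hypothesis on $M$. Hence for extremal $g$,
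\begin{equation}\label{nogain}
\pi(s)\le O(1),\quad\text{uniformly in }s.
\end{equation}
Taking $s$ to be an indicator in the bound $|\pi(s)|\ll_d\HH(s)$, we also see that $g$ remains extremal after conditioning on an event of probability $\gg1$.

\begin{lemma}\label{l:gen}
Let $g$ be extremal. If $V(\hat g_i)$ is a proper subvariety of $Z_i$, depending arbitrarily on $\hat g_i$, then $\Pr(g_i\in V(\hat g_i))\to0$. Also $\Pr(g\in V)\to0$ for every proper subvariety $V$ of $Z=Z_1\times\dots\times Z_4$.
\end{lemma}

\begin{proof}
If the first claim fails, we may condition on the event, and so assume that it always occurs. Suppose first that $V$ does not depend on $\hat g_i$. Cover its real points by real subvarieties and condition on the one containing $g_i$. The minimality of $m$ gives $\Psi(g)-c\log M\le O(1)$, a contradiction.

In general, let $e=\dim Z_i\le d^2$ and apply Theorem \ref{t:part} to the law of $g_i$. Let $s$ be the cell of $g_i$, with an extra symbol for the zero set. For fixed $r$ that symbol has probability $o(1)$, by the case just treated. So
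\[
\HH(s)=e\log r+O(1),\qquad\HH(s|\hat g_i)\le(e-1)\log r+O(1),
\]
with constants independent of $r$. In the last sum of \eqref{gain}, the term with index $j\ne i$ is $\II(g_j;s)\ge0$. Therefore $\pi(s)\ge(\lambda-4\theta e)\log r-O(1)$, which contradicts \eqref{nogain} for large $r$.

The second claim follows from the first, one coordinate at a time.
\end{proof}

\subsubsection*{Slicing along orbits}

Let a subgroup of $\GL_d$ containing all the $Z_i$ act on a variety $\Omega$. Take $j\in\{1,2,3\}$ and a rational map $b:Z_j\to\Omega$. The \emph{chain} with base $b$ at position $j$ is the rational map $\phi=(y_0,\dots,y_4)$ on $Z$ defined by
\[
y_j=b(g_j),\qquad y_{i-1}=g_iy_i\quad(1\le i\le4).
\]
Its fibres are products of subvarieties of the $Z_i$. At a generic point, the $i$th factor has codimension
\[
e_i=\dim Z_iy_i\ \ (i<j),\qquad e_j=\dim(y_{j-1},y_j),\qquad e_i=\dim Z_i^{-1}y_{i-1}\ \ (i>j).
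\]
When $b$ is the constant point $L$ of $\GL_d/L$, a fibre of $\phi$ confines each $g_i$ to a coset of a conjugate of $L$.

\begin{lemma}\label{l:chain}
If $g$ is extremal, then every chain satisfies $e_j\ge(1-4c)e_i$ for all $i$. If $b$ is constant, then the numbers $e_1,\dots,e_4$ and $\dim y_i$ $(i\ne j)$ all lie in an interval $[(1-4c)u,u]$.
\end{lemma}

\begin{proof}
Partition the closure of the image of $\phi$ by Theorem \ref{t:part}, and let $s$ be the cell of $\phi(g)$. By Lemma \ref{l:gen} we may ignore proper subvarieties of $Z$. So for any rational map $\psi$ on $Z$,
\[
\HH(s)\ge\dim\phi\cdot\log r-O(1),\qquad\HH(s|\psi)\le\dim(\phi|\psi)\log r+O(1).
\]
As the fibres are products, $\dim\phi=\sum e_i$, $\dim(\phi|\hat g_i)=e_i$ and $\dim(\phi|g_i)=\dim\phi-e_i$.

Expand \eqref{gain} in terms of $\HH(s)$ and the conditional entropies of $s$. The first has a positive coefficient and the others have negative ones. The estimates above therefore give
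\[
\pi(s)\ge\Big(\dim\phi-\dim(\phi|p)-\theta\sum e_i\Big)\log r-O(1).
\]
By \eqref{nogain} the bracket is not positive. Since $y_0=py_4$,
\[
\dim\phi-\dim(\phi|p)\ge\dim(y_0,y_4)-\dim(y_0,y_4|p)\ge\max\{\dim(y_0|y_4),\dim(y_4|y_0)\}=:u.
\]
Thus $u\le\theta\sum e_i$. Varying $g_i$ alone shows that $e_i\le u$ for $i\ne j$. Hence $e_j\ge(1/\theta-3)u\ge(1-4c)u$.

If $b$ is constant, then also $e_j\le u$, so the same lower bound holds for every $e_i$. In this case $u=\max\{\dim y_0,\dim y_4\}\ge\dim y_i$. Finally, $\dim y_i\ge e_{i+1}$ for $i<j$, and $\dim y_i\ge e_i$ for $i>j$.
\end{proof}

We will choose non-constant bases as follows. Let $P_x$ be a rational family of subspaces of generic codimension $k$ in a fixed vector space. Take a generic real $x_0$, a vector $v_0\in P_{x_0}$ and a complement $P'$ of $P_{x_0}$. The point $v(x)$ of $P_x\cap(v_0+P')$ is rational in $x$, with $v(x_0)=v_0$ and $\dim v\le k$. We call $v$ a \emph{section through $v_0$}.

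\subsubsection*{Finding a subgroup}

Fix an extremal $g$ and write $D_i=D_{Z_i}$. Choose a connected subgroup $H_1$ minimising $D_1(H_1)+\epsilon\dim H_1$, and put $D=D_1(H_1)$.

Consider a chain based at position $2$, and suppose that the stabiliser of a generic $y_2$ has dimension $\dim H_1-t$. Apply the minimality of $H_1$ to the stabiliser of a generic real $y_1$. With Lemma \ref{l:chain} this gives
\begin{equation}\label{key}
e_2\ge(1-4c)e_1\ge(1-4c)(D+\epsilon t).
\end{equation}
In particular, every subgroup $L$ satisfies
\begin{equation}\label{keyL}
D_2(L)\ge(1-4c)\big(D+\epsilon(\dim H_1-\dim L)\big).
\end{equation}

\begin{proposition}\label{p:D}
If $c$ is below an absolute constant, then $D=0$.
\end{proposition}

\begin{proof}
All implied constants in this proof are absolute. Let $x_1$ be the point $H_1$ of $\GL_d/H_1$. The chain with constant base $x_1$ at position $1$ has $e_1=D$, so $e_4=D+O(cD)$. Choose a generic real value $x_3$ of its term $y_3$. The chain with constant base $x_3$ at position $3$ has the same $e_4$. By Lemma \ref{l:chain}, the varieties
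\[
Y=\overline{Z_3x_3},\qquad Y^+=\overline{Z_2Y},\qquad\overline{Z_2y}\quad(y\in Y\text{ generic})
\]
all have dimension $D+O(cD)$. Fix a generic real $y\in Y$ and let $H$ be its stabiliser. Then $H$ is conjugate to $H_1$, and $D_2(H)=D+O(cD)$. Below, $z$ is a generic point of $Z_2$ and $T_z$ is the translated tangent space of $Z_2$.

\smallskip
\noindent\emph{Claim. Let $S\subset\h$ be a subspace of codimension $q$, and put $k=D_2(S)-D_2(H)$. Then $q=O(k+cD)$.}

\smallskip
The space $S_z=S+(T_z\cap\h)$ has dimension $\dim S+k$. Fix a generic real $z_0$. Among the $\ell\in\h^*$ vanishing on $S_{z_0}$, choose $\ell_0$ to maximise the rank of $\omega_\ell(\xi,\eta)=\ell([\xi,\eta])$ on $\h$. Let $\ell(z)\in S_z^\perp\subset S^\perp$ be a section through $\ell_0$, and let $t$ be the generic rank of $\omega_{\ell(z)}$. The radical of $\omega_\ell$ is the Lie algebra $\h_\ell$ of the stabiliser of $\ell$ in $H$.

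Take the chain in the bundle $\GL_d\times^H\h^*$ with base $b(z)=[1,\ell(z)]$ at position $2$. The pair $(\ell(z),zH)$ has dimension at most $k+D_2(H)$. On a fibre $F$ of this pair, the left-invariant form $\ell(z^{-1}dz)$ vanishes. So does its differential, which is $-\omega_\ell$. The tangent spaces of $F$ thus have isotropic images in $\h/\h_\ell$, and $[z,\ell]$ sweeps out at most $t/2$ dimensions as $z$ ranges over $F$. By \eqref{key},
\[
k+D_2(H)+t/2\ge e_2\ge(1-4c)(D+\epsilon t),
\]
so $t=O(k+cD)$.

By Lemma \ref{l:F}(ii), $\s=S_{z_0}\cap\h_{\ell_0}$ is a subalgebra. Since $\h_{\ell_0}$ has codimension at most $t$ in $\h$, we have $D_2(\s)\le D_2(H)+k+t$. Also $\dim\s\le\dim H-q+k$. Lemma \ref{l:Ax} gives a subgroup $L$ with
\[
D_2(L)\le D+O(k+cD),\qquad\dim L\le\dim H-q+O(k+cD).
\]
The claim now follows from \eqref{keyL}.

\smallskip
Next we construct an almost closed subspace. Regard elements of $\mathfrak{gl}_d$ as vector fields on $\GL_d/H_1$, and put
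\[
W=\{\xi:\xi(y)\text{ is tangent to }Y\},\qquad W_z=\{\xi:\xi(y)\text{ is tangent to }z^{-1}Y^+\}.
\]
Then $\h\subset W\subset W_z$, and $W$ and $W_z$ both have dimension $\dim H+D+O(cD)$.

Let $f$ be a local function vanishing on $z^{-1}Y^+$, and let $\xi\in T_z$. Since $Z_2Y\subset Y^+$, the function $\xi f$ vanishes on $Y$. Hence $T_z\subset W_z$, and $(\eta\xi f)(y)=0$ for every $\eta\in W$. If $\xi\in\h$, then $(\xi\eta f)(y)=0$ as well, because $\xi(y)=0$. It follows that
\begin{equation}\label{br}
[T_z\cap\h,W]\subset W_z,\qquad[T_z\cap W,T_z\cap W]\subset W_z.
\end{equation}

Choose $\rho\in W$ by Lemma \ref{l:F}(i) for the bracket $\h\times W\to\mathfrak{gl}_d/W$. Put $S=\{\xi\in\h:[\xi,\rho]\in W\}$, so that $[S,W]\subset W+[\h,\rho]$. By \eqref{br}, $D_2(S)-D_2(H)\le\dim W_z/W=O(cD)$. The claim shows that $S$ has codimension $O(cD)$ in $\h$. This codimension equals $\dim(W+[\h,\rho])/W$.

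For a generic real $z$, set $W'=S+(T_z\cap W)$ and $W''=W_z+[\h,\rho]$. Then $[W',W']\subset W''$. The subspace $\h+T_z$ of $W_z$ has dimension $\dim H+D_2(H)$, so $\dim W''/W'=O(cD)$. Lemma \ref{l:LS} provides a subalgebra $\s$ with $\dist(\s,W)=O(cD)$. As $T_z\subset W_z$ for all generic $z$, we have $D_2(\s)=O(cD)$.

Lemma \ref{l:Ax}, with $\GL_d$ as the ambient subgroup, now gives $L$ with
\[
D_2(L)=O(cD),\qquad\dim L\le\dim H+D+O(cD).
\]
By \eqref{keyL}, $(1-\epsilon)D\le O(cD)$. For small $c$ this forces $D=0$.
\end{proof}

By Lemma \ref{l:chain}, the chain with base $x_1$ at position $1$ is now constant. Write its terms as $y_i=a_ix_1$, with $a_i\in\GL_d(\R)$ and $a_1=1$. Replace $g_i$ by $a_{i-1}^{-1}g_ia_i$. This affects neither extremality nor the function $D_1$, and it puts every $Z_i$ inside $H_1$.

If $H_1$ is soluble, then $\HH(g_i)\le\log M$, and \eqref{triv} contradicts $B_N\to\infty$. So $\h_1$ has a quotient $\g$ which is simple over $\R$. Let $n=\dim\g$. Let $G$ be the adjoint group of $\g$, and denote the projection $H_1\to G$ by a bar.

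\begin{lemma}\label{l:TR}
Let $T,T'\subset\g$ be subspaces with $e=\dim T+\dim T'\le1.8n$. Then for generic $z\in Z_2$,
\[
\dim(T\cap\Ad(\bar z)T')\le(\tfrac12-c_0)e.
\]
\end{lemma}

\begin{proof}
Suppose that $P_z=T'\cap\Ad(\bar z)^{-1}T$ has generic dimension $k>(\frac12-c_0)e$. Note that $0<k\le0.9n$. We use chains for actions of $H_1$, so that $t$ in \eqref{key} is the dimension of the orbit of $y_2$.

If $n\le7000$, then $2k>e-1$, so $\Ad(\bar z)T'=T$ for generic $z$. Take the constant base $T'$ in the Grassmannian of $\g$. Then $e_2=0$, and \eqref{key} shows that $T'$ is fixed by $H_1$. This contradicts simplicity.

If $n>7000$, take a generic real $z_0$ and choose $\xi_0\in P_{z_0}$ by Lemma \ref{l:CD}. Use as base a section $\xi(z)\in P_z\subset T'$ through $\xi_0$. Then $\dim\xi\le\dim T'-k$ and $\Ad(\bar z)\xi(z)\in T$, so $e_2\le e-k$. By \eqref{key},
\[
(1-4c)\,\epsilon\,\tfrac{242}{241}\,k\le e-k<\tfrac{1+2c_0}{1-2c_0}\,k,
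\]
which is false.
\end{proof}

\subsubsection*{The incidence bound}

Let $\mu_1,\mu_3$ be the laws of $\bar g_1,\bar g_3$. We consider triples $(x,h,y)$ in $G(\R)$ with $x,y$ in the supports of $\mu_1,\mu_3$. Such a triple is an incidence between the point $(x,y)$ and the \emph{line} $\{(x',y'):x'hy'=q\}$, where $q=xhy$. Lines are indexed by the pairs $(h,q)$.

\begin{proposition}\label{p:inc}
There is a set of triples, called good, with the following properties.

\textup{(i)} For each $(x,y)$, the $z\in Z_2$ for which $(x,\bar z,y)$ is not good lie in a proper subvariety.

\textup{(ii)} Let $\Gamma$ be a set of good triples on which $\mu_1(x),\mu_3(y)\ge1/R$, and on which $h$ and $xhy$ each take at most $R$ values. Then $|\Gamma|\ll R^{3-c_1}$.
\end{proposition}

\begin{proof}
Let $\mathcal L=\{t\in G:\dim C_G(t)>n/2\}$. Semisimple classes depend on $\operatorname{rank}G\le n/3$ parameters, and finitely many classes share a given semisimple part. Hence $\dim\mathcal L\le5n/6$. Call a variety \emph{thin} if it is a translate of $\mathcal L$, or a coset of $C_G(t)$ with $t\notin\mathcal L$.

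\emph{A tree of partitions.} A node $\nu$ is a product $X'\times Y'$ of non-empty finite sets, together with real varieties $X\supset X'$ and $Y\supset Y'$. Put $e=\dim X+\dim Y$ and $\mu(\nu)=\mu_1(X')\mu_3(Y')$. The root is the product of the supports, with $X=Y=G$. Nodes with $e=0$ are single points, and are the leaves.

At any other node, apply Theorem \ref{t:part} to the normalised measures on $X'$ and $Y'$. Take $r$ large in terms of the complexities of $X$, $Y$ and the thin varieties. Distribute the points on the zero sets, and the singular points, among real varieties of smaller dimension. The remaining points stay in their cells. The children of $\nu$ are the products of the resulting pieces.

A \emph{cell child}, that is, a product of two cells, keeps the varieties $X,Y$ and has mass $O(r^{-e})\mu(\nu)$. The other children have smaller $e$. So the tree is finite. Each point meets at most $2n+1$ pairs $(X,Y)$, and all complexities and numbers of children are bounded.

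Call $(x,h,y)$ good if the following holds at every node containing $(x,y)$ for which $e\le1.8n$ and $x,y$ are smooth points of $X,Y$. The line through $(x,y)$ determined by $h$ meets $X\times Y$ in a variety whose tangent space at $(x,y)$ has dimension at most $(\frac12-c_0)e$. This tangent space embeds in $T\cap\Ad(h)T'$, where $T$ is the left translate of the tangent space of $X$, and $T'$ is the right translate of that of $Y$. So Lemma \ref{l:TR} gives (i).

Put $\alpha=\frac12+c_1$ and $\beta=\frac12(1-c_0)$. We claim that for every line $l$, thin variety $V$ and node $\nu$,
\begin{align}
\sum_{\nu'\text{ below }\nu,\ \nu'\cap l\ne\emptyset}\mu(\nu')^\alpha&\ll\mu(\nu)^\alpha,\label{treea}\\
\sum_{(x,y)\in\nu\cap l\text{ good},\ x\in V}(\mu_1(x)\mu_3(y))^\beta&\ll\mu(\nu)^\beta.\label{treeb}
\end{align}
The first sum includes $\nu$ and all its descendants which meet $l$.

A line is the graph of a bijection, so it meets $X\times Y$ in dimension at most $e/2$. It therefore meets $O(r^{e/2})$ cell children. The points of cell children counted in \eqref{treeb} lie on a variety of dimension at most $(\frac12-c_0)e$. This follows from goodness if $e\le1.8n$, and from $\dim V\le5n/6$ otherwise. So they occupy $O(r^{(1/2-c_0)e})$ cell children.

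For large $r$, the masses of the cell children concerned, raised to the power $\alpha$ or $\beta$ respectively, sum to at most half of $\mu(\nu)^\alpha$ or $\mu(\nu)^\beta$. There are $O(1)$ other children, all with smaller $e$. Both estimates follow by induction on $e$ and, for fixed $e$, on the height of $\nu$.

\emph{Few $h$ lie in a coset of a centraliser.} Write $|\Gamma|=R^3/K$. Repeatedly delete the triples containing a value of $x$ or $h$ which occurs in fewer than $R^2/4K$ remaining triples. At least half of $\Gamma$ survives, and we keep the name $\Gamma$ for that part.

Suppose that a thin coset $V$ of a centraliser contains $Q$ of the surviving values of $h$. These occur in at least $QR^2/4K$ triples, of which at least $Q/4K$ share the same $y$ and $q$. So the thin variety $V'=qy^{-1}V^{-1}$ contains at least $Q/4K$ surviving values of $x$. These occur in at least $QR^2/16K^2$ triples. By \eqref{treeb} at the root, each of the at most $R^2$ lines carries $O(R^{1-c_0})$ triples with $x\in V'$. Thus
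\begin{equation}\label{cent}
Q\ll K^2R^{1-c_0}.
\end{equation}

\emph{Counting pairs.} Let $\sigma=c_0/2$ and $\tau=R^{2\sigma-2}$. Assign each point to the first node containing it which has mass at most $\tau$ or is a leaf. This splits the at most $R^2$ points occurring in $\Gamma$ into parts of size at most $R^{2\sigma}$. By \eqref{treea}, a line meets $O(\tau^{-\alpha})$ nodes of mass greater than $\tau$. Hence it meets $O(R^{1-\sigma+2c_1})$ parts.

Count the pairs of triples $(x,h,y),(x',h,y')$ in $\Gamma$ which lie on the same line and in the same part. By Cauchy--Schwarz there are $\gg K^{-2}R^{3+\sigma-2c_1}$ of them. Put $t=x^{-1}x'$.

If $t\in\mathcal L$, then $x'$ lies in the thin variety $x\mathcal L$. By \eqref{treeb}, each of the at most $R^3$ triples has $O(R^{\sigma(1-c_0)})$ such partners.

If $t\notin\mathcal L$, there are at most $R^{2+2\sigma}$ choices for the two points. The equation $h^{-1}th=yy'^{-1}$ then confines $h$ to a coset of $C_G(t)$, and \eqref{cent} applies. Altogether
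\[
K^{-2}R^{3+\sigma-2c_1}\ll R^{3+\sigma(1-c_0)}+K^2R^{3+2\sigma-c_0}.
\]
Whichever term dominates, $K\gg R^{c_1}$.
\end{proof}

\subsubsection*{End of the proof}

By Lemma \ref{l:gen} and Proposition \ref{p:inc}(i), the triple $(x,h,y)=(\bar g_1,\bar g_2,\bar g_3)$ is good with probability $1-o(1)$. Condition on this event. Then $g$ is still extremal, and the new laws of $x,y$ are at most $2\mu_1,2\mu_3$. Let $\mu_2,\mu_4$ be the new laws of $h$ and $q=xhy$. Let $k_1,\dots,k_4$ be the integer ceilings of $-\log_2$ of $\mu_1(x),\mu_2(h),\mu_3(y),\mu_4(q)$.

Fix the vector $k=(k_1,\dots,k_4)$. By Proposition \ref{p:inc}(ii), the number of possible triples is $O(2^{(3-c_1)\max k_i})$. It is also at most $2^{\sum k_i-\max k_i}$, since any three of $x,h,y,q$ determine the fourth. A weighted geometric mean of these bounds is $O(2^{(3/4-2c_2)\sum k_i})$. Moreover $\HH(k)\le c_2\log2\cdot\mathbb E\sum k_i+O(1)$. It follows that
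\begin{equation}\label{entinc}
\HH(x,h,y)\le(\tfrac34-c_2)\big(\HH(x)+\HH(h)+\HH(y)+\HH(q)\big)+O(1).
\end{equation}

Write $\Sigma=\HH(x)+\HH(h)+\HH(y)$ and $J=\Cor(\bar g)$. Then $\HH(x,h,y)\ge\Sigma-J$. As in \eqref{triv}, each of $\HH(q)$, $\HH(h)$ and $\HH(\bar g_4)$ is at most $\HH(\bar p)+J$. So \eqref{entinc} gives $\Sigma\le(3-4c_2)\HH(\bar p)+7J+O(1)$, and hence
\[
\Psi(\bar g)\le\big((1+c)(1-c_2)-1\big)\HH(\bar p)+(8\theta-\lambda)J+O(1)\le-\tfrac{c_2}2\HH(h)+O(1).
\]
By Lemma \ref{l:TR} the image of $Z_2$ in $G$ is not a point, so $\HH(h)\to\infty$ by Lemma \ref{l:gen}. Thus $\Psi(\bar g)\to-\infty$.

Finally, slice by $s=\bar g$. Formula \eqref{gain} reads
\[
\pi(s)=\II(p;s)+(\lambda-\theta)\sum_i\II(g_i;s)+\lambda\sum_i\big(\II(\hat g_i;s)-\HH(s)\big).
\]
Each mutual information here is at least the entropy of the corresponding projection to $G$. Therefore $\pi(s)\ge-\Psi(\bar g)\to\infty$, which contradicts \eqref{nogain}. \qed

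\subsection{Proof of Theorem \ref{t:main} and Corollaries \ref{c:cover}, \ref{c:unitary}}

The entries of a finite set of matrices generate a field which embeds in $\C$, and $\GL_d(\C)\le\GL_{2d}(\R)$. A coset of a soluble group meets any subgroup in a coset of a soluble group or not at all. So Theorem \ref{t:ent} applies over $\F$. Taking the $g_i$ independent and uniform on a finite set $B$, we get
\begin{equation}\label{four}
|B^4|\gg_d|B|^{1+c}M_B^{-c},
\end{equation}
where $M_B$ is the largest number of elements of $B$ in a coset of a soluble subgroup.

Suppose that $|B\cap xS|=M_B$. Each coset $bxS$ with $b\in B$ contains at least $M_B$ elements of $BB$. Hence
\begin{equation}\label{cov}
B\text{ is covered by at most }|BB|/M_B\text{ left cosets of }xSx^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that one of the energies equals $|A|^3/K$. We use Tao's non-commutative Balog--Szemer\'edi--Gowers theorem \cite{Tao}. It gives a finite set $B$ with $|B^4|\ll K^{O(1)}|B|$, a translate of which contains $\gg K^{-O(1)}|A|$ elements of $A$. All these constants are absolute. By \eqref{four} and \eqref{cov}, $B$ is covered by $O_d(K^{O(1)})$ cosets of a soluble subgroup. So $M\gg_dK^{-O(1)}|A|$, as required.
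\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cover}]
By \eqref{cs} and Theorem \ref{t:main}, $M_A\gg_dK^{-1/\delta}|A|$. Now apply \eqref{cov}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:unitary}]
Intersect the subgroup from Corollary \ref{c:cover} with $\mathrm U_d(\C)$. By Mal'cev's theorem \cite[Theorem 3.6]{We}, a soluble linear group has a triangularisable subgroup of index $O_d(1)$. A triangularisable group of unitary matrices lies in a maximal torus $T$. This proves the first statement.

If a coset of $T$ contains $\kappa|A|$ elements of a $K$-approximate group $A$, then $A^2\cap T$ is a $2K^3$-approximate group which $O(K^{O(1)}/\kappa)$-controls $A$, see \cite[Section 2]{BGTnote}. The second statement follows.
\end{proof}

\section{Appendix: Almost Closed Subspaces, Algebraic Subalgebras and Large Orbits}

\begin{proof}[Proof of Lemma \ref{l:LS}]
A \emph{tower} is a sequence of subspaces $V_0\supset V_1\supset\dots\supset V_6$ with $[V_l,V_l]\subset V_{l-1}$ for $l\ge1$. Its \emph{width} is $\dim V_0/V_6$. A tower of width zero is a subalgebra. We first find a tower within distance $O(k)$ of $W$. We then show that a tower of width $w$ is within distance $O(w)$ of a tower of width at most $w/2$. Summing a geometric series proves the lemma.

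\emph{The first tower.} Put $r(x)=\dim([x,W]+W)/W$. Then $r\le k$ on $W$ and $r(x+y)\le r(x)+r(y)$. By the Jacobi identity, $r([x,y])\le2r(x)+2r(y)$.

Start with $P_1=W_1=W$. Suppose that $P_j\subset W\subset W_j$ are given, with $r=O_j(k)$ on $W_j$. Choose $\rho\in W_j$ by Lemma \ref{l:F}(i) for the bracket on $P_j\times W_j$, taken modulo $W_j$. Put
\[
P_{j+1}=\{x\in P_j:[x,\rho]\in W_j\},\qquad W_{j+1}=W_j+[P_j,\rho].
\]
Both dimensions change by at most $r(\rho)$. Also $[P_{j+1},W_j]\subset W_{j+1}$, and $r=O_j(k)$ on $W_{j+1}$. Let $V_l$ be the span of all brackets of at most $2^{6-l}$ elements of $P_{64}$. This is a tower lying between $P_{64}$ and $W_{64}$.

\emph{Subdividing a layer.} Given a tower of width $w$, choose $j\in\{1,2\}$ with $\dim V_{j-1}/V_j\le w/2$. Put $m=1$, $R_0=V_j$ and $R_1=V_{j-1}$. We then have subspaces
\begin{equation}\label{flag}
V_6\subset\dots\subset V_j\subset R_0\subset\dots\subset R_m,\qquad[V_j,R_i]\subset R_{i+1}\quad(i<m),
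\end{equation}
with $[V_l,V_l]\subset V_{l-1}$ for $l>j$. The following operation doubles $m$ and increases $j$ by one, without changing the two ends of the flag $R_0\subset\dots\subset R_m$.

For each $i<m$, choose $\rho_i\in R_i$ by Lemma \ref{l:F}(i) for the bracket on $V_{j+1}\times R_i$, taken modulo $R_i$. Put
\[
R_{i+1/2}=R_i+[V_{j+1},\rho_i],\qquad V_l'=\{x\in V_l:[x,\rho_i]\in V_l\text{ for all }i\}\quad(l\ge j).
\]
By the Jacobi identity, $[V_l',V_l']\subset V_{l-1}'$. The codimension of $V_l'$ in $V_l$ is at most $m\dim R_m/V_l$.

Let $y\in V_{j+1}'$. Then $[y,\rho_i]\in R_i$, so $[y,R_i]\subset R_{i+1/2}$ by the choice of $\rho_i$. For $x\in V_{j+1}$,
\[
[y,[x,\rho_i]]=[x,[y,\rho_i]]+[[y,x],\rho_i]\in[V_j,R_i]\subset R_{i+1}.
\]
So $[y,R_{i+1/2}]\subset R_{i+1}$. Thus \eqref{flag} holds for the spaces $V_l'$, the index $j+1$ and the refined flag.

After three such operations we have $m=8$ and $j\le5$. Moreover $\dim R_8/R_0\le w/2$ and $\dim R_8/V_6=O(w)$.

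\emph{The new tower.} Apply Lemma \ref{l:F}(ii) with $P=Q=V_j$ to obtain a functional $\ell$. Define
\[
L_i=\{x\in V_j:\ell([x,R_i])=0\},\qquad0\le i\le6.
\]
Since $V_j\subset R_0$, each $L_i$ lies in the radical of the form on $V_j$. Hence $[L_i,L_i]\subset V_j$. For $x,y\in L_i$ and $v\in R_{i-1}$, both $[x,v]$ and $[y,v]$ lie in $R_i$, so
\[
\ell([[x,y],v])=\ell([x,[y,v]])-\ell([y,[x,v]])=0.
\]
Therefore $[L_i,L_i]\subset L_{i-1}$, and the $L_i$ form a tower. Its width is at most $\dim R_6/R_0\le w/2$.

Finally, $\ell$ vanishes on $[V_{j+1},V_{j+1}]\subset V_j$. So $L_0\cap V_{j+1}$ has codimension at most $\dim R_0/V_{j+1}=O(w)$ in $V_{j+1}$. The new tower is thus within distance $O(w)$ of the old one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:Ax}]
We first prove the statement over $\C$, with $2k$ in place of $4k$ and without the bound on complexity.

Let $\tilde S\le H$ be the connected group whose Lie algebra is the algebraic hull of $\s$. Let $S_0$ be the largest connected algebraic subgroup with $\s_0\subset\s$. By Chevalley's theorem \cite[\S7]{Bo}, $[\tilde\s,\tilde\s]=[\s,\s]$ is algebraic. So $\tilde S/S_0=U\times Q$, with $U$ a vector group and $Q$ a torus. By the maximality of $S_0$, the space $\s/\s_0$ meets the Lie algebra of $U$ trivially.

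The distribution $T_x\cap\s$ on $X$ is integrable. For generic $x$, the germ of its leaf is $x\mathcal F$ with $\mathcal F\subset\exp\s$, and it has codimension $k$ in $X\cap xH$. So the Zariski closure $V$ of $\mathcal F$ has dimension at most $\dim\mathcal F+k$. Let $L_x$ be the algebraic group generated by $V$ and $S_0$, and write $L_x/S_0=U_x\times Q_x$. We show that $q:=\dim\mathfrak l_x/(\mathfrak l_x\cap\s)$ is at most $k$.

Let $u$ denote linear coordinates on $U_x$, and let $z_1,\dots,z_b$ be logarithms of a basis of characters of $Q_x$. As functions on $\mathcal F$, modulo constants, the $u$ are independent over $\C$ and the $z$ are independent over $\mathbb Q$. Ax's theorem \cite{Ax} states that $\C(z,e^z)$ has transcendence degree at least $b+\operatorname{rank}dz$. Adjoining the matrix entries raises the transcendence degree by at least as much as the rank. So $\C(V)(z)$ has transcendence degree at least $b+\dim\mathcal F$.

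On the other hand, $(u,z)$ satisfies $q$ independent linear equations on $\mathcal F$, and no combination of them involves $u$ alone. So the transcendence degree is at most $\dim V+b-q$. Hence $q\le k$.

The torus $Q$ has countably many subtori, so $Q_x$ equals a fixed $Q'$ for a Zariski dense set of $x$. Let $\s'\subset\s$ be the preimage of the Lie algebra of $U\times Q'$. For these $x$ we have $T_x\cap\s\subset\mathfrak l_x\cap\s\subset\s'$, and so $D_X(\s')=D_X(\s)$. Also $\dim\s'/\s_0\le\dim Q'\le\dim\mathfrak l_x/\s_0$. Fix one such $x$ and put $L=L_x$. Then $\mathfrak l\cap\s$ has codimension at most $k$ in both $\mathfrak l$ and $\s'$. Thus $\dim L\le\dim\s+k$ and $D_X(L)\le D_X(\s)+k=D_X(H)+2k$.

If the complexity of $L$ could not be bounded, an ultraproduct of bad cases would contradict what we have just proved, since an ultrapower of $\C$ is isomorphic to $\C$. Finally, intersect $L$ with its complex conjugate. The result is defined over $\R$, and $D_X(L)-D_X(H)$ at most doubles.
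\end{proof}

\begin{proof}[Proof of Lemma \ref{l:CD}]
The algebra $\g$ is either a real form of a complex simple algebra or a complex simple algebra regarded as real. In both cases that complex algebra has rank $r\ge40$. On passing to the complex span of $P$, it suffices to show the following for complex simple $\g$ of dimension $n$. If $\dim[\g,\xi]\le t$ for all $\xi\in P$, then $t\ge\min\{\frac{242}{241}\dim P,\,0.95n\}$.

The subspaces of a given dimension satisfying this hypothesis form a closed invariant subset of a Grassmannian. By Borel's fixed point theorem, we may assume that $P$ is stable under a Borel subalgebra $\mathfrak t\oplus\mathfrak n$. Let $P_+=P\cap\mathfrak n$. There are finitely many nilpotent orbits, and each meets $\mathfrak n$ in half its dimension \cite{Sp}. Hence $t\ge2\dim P_+$.

Let $J$ be the set of simple roots whose root spaces lie in $P$, and $J^c$ its complement. Write $N_J$ for the number of positive roots supported on $J$, so that $N_J\le2|J|^2$. Stability has three consequences:
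\begin{itemize}
\item $P$ contains the root space of every positive root whose support meets $J$;
\item every negative root occurring in $P$ is supported on $J$;
\item $P\cap\mathfrak t$ is annihilated by $J^c$.
\end{itemize}
So $\dim P\le\dim P_++N$, where $N=N_J+|J|\le3|J|^2$. Each path in the Dynkin diagram from $J$ to $J^c$ sums to a root, so $\dim P_+\ge N_J+|J||J^c|$.

If $|J^c|\ge r/20$, then $\dim P_+\ge N+\frac12|J||J^c|\ge\frac{121}{120}N$, and so $t\ge\frac{242}{241}\dim P$. Otherwise $t\ge n-r-2N_{J^c}\ge n-r-r^2/100\ge0.95n$, since $n\ge r^2$.
\end{proof}

\end{document}
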